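\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{definition}{Definition}

\newcommand{\RM}{\mathbb R}
\newcommand{\CM}{\mathbb C}
\newcommand{\ZM}{\mathbb Z}
\newcommand{\TM}{\mathbb T}
\newcommand{\Kt}{\mathcal K}
\newcommand{\Bt}{\mathcal B}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Zt}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}

\title[Quasi-periodic Navier--Stokes attractors]{Versal deformations of steady flows and\\ quasi-periodic Navier--Stokes attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

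\begin{abstract}
When a steady flow loses its stability through several oscillating modes, invariant tori may branch off. In the forties, Landau and Hopf suggested that a viscous fluid acquires in this way more and more frequencies. Later, Kolmogorov conjectured that the dimension of minimal attractors grows without bound with the Reynolds number. In this paper, we construct steady solutions of the Navier--Stokes equations on the standard two-torus with any number of neutral modes and no unstable one, together with a deformation which detunes the neutral eigenvalues independently. We deduce that, for each $n\geq 2$, there is a time-independent force for which the equations have an attracting $n$-torus carrying a quasi-periodic motion. This proves the weak form of Kolmogorov's conjecture in dimension two, when the force is allowed to vary with the Reynolds number.
\end{abstract}

\maketitle
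\tableofcontents

\section{Introduction}

A viscous fluid stirred by a constant force settles down if the force is weak, and may move in a complicated way if it is strong. A first description of the passage between the two regimes is due to Landau and Hopf: each loss of stability should add a frequency, so that the motion takes place on attracting tori of increasing dimension~\cite{Hopf,Landau}. Hopf exhibited this behaviour in a model equation. Ruelle and Takens then observed that quasi-periodicity is easily destroyed by perturbations~\cite{RT}. This debate left aside a more elementary question: do the Navier--Stokes equations have such tori at all?

In the late fifties, Kolmogorov made two conjectures, which were reported by Arnold~\cite{Arnold,AK}. A {\em minimal attractor} is a compact invariant set which attracts a neighbourhood of itself and contains no smaller such set. The weak conjecture says that the largest dimension of a minimal attractor tends to infinity with the Reynolds number. The strong one says the same of the smallest dimension. The choice of the force matters: on the square torus, Marchioro showed that a force in the lowest Fourier mode gives a globally stable steady flow at all Reynolds numbers~\cite{Marchioro}.

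The classical dimension estimates concern the {\em global} attractor~\cite{BV,CFT,Liu}. Their lower bounds come from unstable manifolds and give no information on stable regimes. Chenciner--Iooss and Sell found conditions for a torus to bifurcate into a larger one, but did not verify them for a fluid~\cite{CI,Sell}. Bifurcations of periodic solutions were established in particular cases by Chen--Price and Arioli--Koch~\cite{ArioliKoch,CP}. Montalto constructed stable quasi-periodic solutions whose frequencies are supplied by a time-dependent force~\cite{Montalto}. Closest to our subject is the work of Vakulenko, who used the realisation method of Pol\'a\v cik to obtain complicated dynamics in the Boussinesq system, with a heat source and boundary data among the adjustable parameters~\cite{Polacik,Vakulenko}. For the Navier--Stokes equations themselves, on a fixed domain and with a steady force, we know of no earlier example of minimal attractors of unbounded dimension.

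We will show that {\em for every $n\geq 2$ there is a time-independent force, given by a trigonometric polynomial, for which the Navier--Stokes equations on $\RM^2/2\pi\ZM^2$ have an exponentially attracting $n$-torus carrying a Diophantine quasi-periodic motion.} Both the force and the velocity have zero mean. The precise statement is in~\ref{SS::main}.

Our plan comes from the work of Garay and van Straten on singular points of analytic vector fields~\cite{GvS}. To find the invariant manifolds which vanish at a resonance, they add one {\em detuning parameter} for each eigenvalue and take the resonant monomials as new variables. They then normalise over a Cantor set of frequencies and solve for the parameters only at the end. At a multiple Hopf point, this produces quasi-periodic tori. We follow the same steps, the singular point being a steady flow. Their convergence theorem is finite dimensional and we do not use it; a theorem of Moser takes its place.

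The basic example is the resonance of three waves:
\begin{equation}\label{E::three}
\left\{\begin{aligned}
\dot z_1&=(\mu+i\nu)z_1-z_2z_3\\
\dot z_2&=-z_2+z_1\bar z_3\\
\dot z_3&=-z_3+z_1\bar z_2
\end{aligned}\right.
\end{equation}
This system is well known in plasma physics~\cite{VR,WFO}. For suitable $\mu,\nu$, the first wave grows and feeds the two others, and the motion settles on a two-torus. Its nonlinear terms are those of three Fourier modes of a planar fluid. So many independent copies of it would give large tori, provided that we can prescribe the linear terms.

This is the main difficulty. For an abstract vector field, detuning parameters come for free. For a fluid, we may only choose the steady flow. It has to make many modes neutral while keeping the infinitely many others stable.

We obtain it in two limits. Small eddies act on large scales through a stress proportional to the velocity: this is the anisotropic kinetic alpha effect of Frisch, She and Sulem~\cite{FSS}. We prove that {\em any} such stress can be produced, including one which imitates a fast uniform drift. Averaging along this drift turns the remaining stress into a Fourier multiplier, which can be concentrated on chosen modes. The use of fast oscillations to generate commutators is borrowed from control theory, see Agrachev and Sarychev~\cite{AS}.

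Our force depends on $n$ and our attractors are local. We do not prove Kolmogorov's conjecture for a force of fixed shape, nor in dimension three, and we obtain no rate of growth for the dimension.

\section{Resonant models and their tori}

We first find the tori in finite dimensional models with arbitrary linear terms.

\subsection{The Navier--Stokes vector field}
\label{SS::NS}
We take the viscosity equal to $1$. A divergence-free velocity of zero mean on $\TM^2=\RM^2/2\pi\ZM^2$ is written $(-\partial_2\psi,\partial_1\psi)$, where $\psi$ has zero mean. With the force $(-\partial_2F,\partial_1F)$, the equations become
\begin{equation}\label{E::NS}
\partial_t\psi=\Delta\psi+Q(\psi,\psi)+F,
\end{equation}
where
$$Q(\psi,\chi)=-\tfrac12\Delta^{-1}\big(J(\psi,\Delta\chi)+J(\chi,\Delta\psi)\big)$$
and $J(\psi,\chi)=\partial_1\psi\,\partial_2\chi-\partial_2\psi\,\partial_1\chi$. They define a global semiflow on the Sobolev space $H^3$. We use the standard facts on semilinear parabolic equations as found in~\cite{Henry}.

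We identify wave vectors with Gaussian integers and put
$$k\cdot q=\Re(\bar kq),\qquad q\wedge k=\Im(\bar qk),\qquad e_k(x)=e^{ik\cdot x}.$$
Then $2Q(e_q,e_k)=c(q,k)e_{k+q}$, with $c(-k,k)=0$ and otherwise
\begin{equation}\label{E::c}
c(q,k)=\frac{(q\wedge k)(|k|^2-|q|^2)}{|k+q|^2}=\Im\Big(\frac{k+q}{\bar k+\bar q}\,\bar q\,\bar k\Big).
\end{equation}
In particular $|c(q,k)|\le|q||k|$.

Any real trigonometric polynomial $\Psi$ of zero mean is a singular point of \eqref{E::NS} for the force
$$F_\Psi=-\Delta\Psi-Q(\Psi,\Psi).$$
The linear part at this point is $L_\Psi=\Delta+2Q(\Psi,-)$.

\subsection{The detuned model}
Let $\Kt$ be a finite set of Gaussian integers with positive real part, and write $\pm\Kt=\Kt\cup(-\Kt)$. For $z\in\CM^\Kt$ we put $z_{-k}=\bar z_k$. To a vector of {\em detuning parameters} $\zeta\in\CM^\Kt$ we attach the field
$$Y_\zeta:\qquad \dot z_k=\zeta_kz_k+\frac12\sum_{p,q\in\pm\Kt,\ p+q=k}c(p,q)z_pz_q .$$
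A {\em resonance} is a relation $k=p+q$ between elements of $\Kt$. Every vanishing sum of three elements of $\pm\Kt$ comes from a resonance. The {\em frequency space} is
$$V=\{\omega\in\RM^\Kt:\ \omega_k=\omega_p+\omega_q\text{ for each resonance }k=p+q\}.$$
The rotations $z_k\mapsto e^{i\omega_k}z_k$, $\omega\in V$, form a torus of dimension $n=\dim V$ which preserves $Y_\zeta$. We identify it with $\TM^n$, and $V$ with $\RM^n$.

\subsection{Bruno variables}
The resonant monomials $|z_k|^2$ and $z_k\bar z_p\bar z_q$ are invariant under $\TM^n$. They play the part of the Bruno variables of~\cite{GvS}. The action on $(\CM^*)^\Kt$ is free, so $Y_\zeta$ induces a field on the quotient. A zero of this field is an invariant $n$-torus of $Y_\zeta$. Adding an element of $iV$ to $\zeta$ changes the frequencies on this torus but not the quotient field.

\begin{definition}
The pair $(\Kt,\zeta)$ is {\em stable} if the quotient field has a zero at which all eigenvalues have negative real part.
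\end{definition}

\subsection{Three waves}
Take $k_1=2+2i$, $k_2=1-i$, $k_3=1+3i$, and write $z_j$ for $z_{k_j}$. The only resonance is $k_1=k_2+k_3$, so $n=2$. By \eqref{E::c}, the coefficients of $z_2z_3$, $z_1\bar z_3$, $z_1\bar z_2$ in the three equations are
$$c_1=4,\qquad c_2=-4,\qquad c_3=-12/5 .$$
Replace $z_j$ by $s_jz_j$, where the real numbers $s_j$ satisfy
$$s_1^2=\frac1{c_2c_3},\quad s_2^2=\frac{-1}{c_1c_3},\quad s_3^2=\frac{-1}{c_1c_2},\quad s_1s_2s_3=\frac{-1}{c_1c_2c_3}.$$
For $\zeta=(\mu+i\nu,-1,-1)$, this gives the system \eqref{E::three}.

The function $|z_2|^2-|z_3|^2$ decays like $e^{-2t}$, so it suffices to study its zero set. There we put $U=|z_2|^2$ and $a+ib=z_1\bar z_2\bar z_3/U$. The arguments of $z_2$ and $z_3$ both have derivative $b$, and the quotient field is
$$\dot a=\mu a-\nu b+2b^2-U,\qquad \dot b=\mu b+\nu a-2ab,\qquad \dot U=2U(a-1).$$
It vanishes at
\begin{equation}\label{E::eq}
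a=1,\qquad b=\frac\nu{2-\mu},\qquad U=\mu(1+b^2).
\end{equation}
For $\mu=1/2$ and $\nu=3$, we get $b=2$, $U=5/2$ and the characteristic polynomial
$$\lambda^3+\lambda^2+\tfrac{37}4\lambda+\tfrac{15}2 .$$
As $37/4>15/2$, the Routh--Hurwitz criterion shows that the pair is stable. On the torus, $z_1$ has modulus $\sqrt5$ and frequency $2b=4$.

\subsection{Five waves}
To reach odd dimensions, we add $k_4=1-2i$ and $k_5=1+4i$. The only new resonance is $k_1=k_4+k_5$, so $n=3$. Its coefficients $9,-54/5,-18/17$ have the same signs as before. After a real rescaling of $z_4,z_5$, the first equation of \eqref{E::three} acquires the term $-z_4z_5$. With $\zeta_4=\zeta_5=-g+2i$, $g>0$, the new equations are
$$\dot z_4=(-g+2i)z_4+c\,z_1\bar z_5,\qquad \dot z_5=(-g+2i)z_5+c\,z_1\bar z_4,$$
for some $c>0$. We keep $\mu=1/2$, $\nu=3$.

The function $|z_4|^2-|z_5|^2$ decays like $e^{-2gt}$. On its zero set, put $W=|z_4|^2$ and $\vartheta=\arg(z_1\bar z_4\bar z_5)$. Then
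$$\dot W=2W(c|z_1|\cos\vartheta-g),\qquad \dot\vartheta=\tfrac{d}{dt}\arg z_1-4-2c|z_1|\sin\vartheta,$$
and in the equations for $a,b,U$ the number $\mu+i\nu$ is replaced by $\mu+i\nu-We^{-i\vartheta}/|z_1|$. This system extends analytically to $W=0$.

Consider first $W$ as a parameter. For $W=0$, the equations for $(a,b,U,\vartheta)$ have the linearly stable zero $(1,2,5/2,0)$. It persists for small $W$, with $\vartheta=O(W)$. Thus $\mu$ is lowered by $W/\sqrt5+O(W^2)$, while $\nu$ changes by $O(W^2)$. By \eqref{E::eq}, the quantity $|z_1|^2=1+b^2$ has positive derivative with respect to $\mu$. Hence, along this branch,
$$c|z_1|\cos\vartheta=c\sqrt5-c'W+O(W^2),\qquad c'>0 .$$
For $g$ slightly below $c\sqrt5$, the full system therefore has a zero with $W>0$ small. Four of its eigenvalues stay close to the stable ones. Computing the Jacobian determinant by a Schur complement, we find that the fifth is $-2c'W(1+o(1))$. So this pair is stable too.

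\subsection{Tori of any dimension}
\label{SS::stable}
\begin{proposition}
For any $n\geq2$ and $R_0>0$, there is a stable pair $(\Kt,\zeta^0)$ such that $\dim V=n$, $\zeta^0$ is orthogonal to $iV$, and $\Re k>R_0$ for all $k\in\Kt$.
\end{proposition}
\begin{proof}
Multiplying the wave vectors by a positive integer $s$ multiplies the coefficients by $s^2$. This is undone by rescaling $z$. Write $n$ as a sum of $2$'s and $3$'s, and take the union of the corresponding examples, multiplied by distinct powers of $10$ larger than $R_0$. The real parts in the examples are $1$ or $2$, so no resonance involves two different powers. The field is thus a product of stable ones. Finally, we subtract from $\zeta$ its component in $iV$.
\end{proof}

\section{The versal deformation of a steady flow}

In this section we realise the detuning parameters by steady flows.

\subsection{Functional analytic setting}
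For $\psi=\sum_{k\neq0}\psi_ke_k$, we use the norms
$$|\psi|_s=\Big(\sum|k|^{2s}|\psi_k|^2\Big)^{1/2},\qquad |\psi|_X=\Big(\sum\big(|k||\psi_k|\big)^{4/3}\Big)^{3/4},$$
which define the spaces $H^s$ and $X$. We have $X\subset H^1$. By H\"older's inequality $H^2\subset X$, and
\begin{equation}\label{E::tail}
|\psi|_X\le CN^{-1/2}|\psi|_2\qquad\text{if $\psi_k=0$ for $|k|\le N$.}
\end{equation}
So this inclusion is compact. By Young's inequality, $Q$ is bounded from $X\times X$ to $H^0$. It is also bounded from $H^3\times H^3$ to $H^2$.

We now enlarge the class of the operators $L_\Psi$. Define a row and a column by
$$\rho(p)=\Big(\frac p{\bar p},\ \frac{\bar p}p\Big),\quad\rho(0)=0,\qquad \gamma(k)=\begin{pmatrix}\bar k\\ k\end{pmatrix},$$
and use the same letters for the corresponding Fourier multipliers. A {\em stress} is a trigonometric polynomial $\beta=\sum\beta_qe_q$ with values in $2\times2$ matrices. We put $\|\beta\|=\sum|\beta_q|$ and $T_\beta=\rho\,\beta\,\gamma$, that is
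$$T_\beta e_k=\sum_qt(k,q)e_{k+q},\qquad t(k,q)=\rho(k+q)\beta_q\gamma(k).$$
This operator maps $H^{s+1}$ to $H^s$. Its norm from $H^1$ to $H^0$ is at most $C\|\beta\|$. We say that $\beta$ is {\em real} if
$$\beta=\begin{pmatrix}b&b'\\-\overline{b'}&-\bar b\end{pmatrix}$$
for some complex functions $b,b'$. In this case $\overline{t(k,q)}=t(-k,-q)$, so $T_\beta$ preserves real functions.

Two examples will be needed. The constant real stress with $b=i\bar v/2$, $b'=0$ gives the drift $v\cdot\nabla$. And by \eqref{E::c}, we have $L_\Psi=\Delta+T_{\beta(\Psi)}$ with
\begin{equation}\label{E::flow}
\beta(\Psi)=\sum_q\Psi_qD(q)e_q,\qquad D(q)=\tfrac i2\diag(-\bar q,q).
\end{equation}
We will also use the matrix
$$M(p)=\gamma(p)\rho(p)=\begin{pmatrix}p&h(p)\\ \overline{h(p)}&\bar p\end{pmatrix},\qquad h(p)=\frac{\bar p^2}p,\quad h(0)=0.$$

\subsection{The versal deformation theorem}
\label{SS::versal}
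Let $\Bt\subset\CM^\Kt$ be the polydisc $|\zeta_k|\le1/4$, and put $\zeta_{-k}=\bar\zeta_k$. By a {\em family} of stresses, or of flows, we mean a continuous map from $\Bt$ to trigonometric polynomials of bounded degree. Let $P_k$ be the Fourier projection on $e_k$, and let $0<\delta\le1/16$.

\begin{definition}
A family $L(\zeta)=\Delta+T_{\beta(\zeta)}$, with $\beta(\zeta)$ real, is {\em $\delta$-versal} if there is a vector $v\in\CM$ such that:
\begin{enumerate}
\item[{\rm 1)}] $|v\cdot m|\geq2$ for every non-zero sum $m$ of at most three elements of $\pm\Kt$;
\item[{\rm 2)}] the spectrum of $L(\zeta)$ in $\Re\lambda\geq-1/2$ consists of algebraically simple eigenvalues $\lambda_k(\zeta)$, $k\in\pm\Kt$, with
$$|\lambda_k(\zeta)-i\,v\cdot k-\zeta_k|<\delta;$$
\item[{\rm 3)}] their spectral projections satisfy $\|\Pi_k(\zeta)-P_k\|_{H^0\to X}<\delta$.
\end{enumerate}
\end{definition}

\begin{theorem}
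There is a constant $R_0$, depending only on the cardinality of $\Kt$, with the following property. If $\Re k>R_0$ for all $k\in\Kt$, then for each $\delta$ there is a family of real flows $\Psi(\zeta)$ such that $L_{\Psi(\zeta)}$ is $\delta$-versal.
\end{theorem}

By Brouwer's theorem, the eigenvalues $\lambda_k$, $k\in\Kt$, then take all values near the points $i\,v\cdot k$, independently of each other. It is in this sense that the deformation is versal.

The proof occupies the rest of the section. We will compare resolvents on the closed set
$$\Zt_v=\{(\zeta,\lambda):\ \Re\lambda\geq-\tfrac12,\ \ |\lambda-i\,v\cdot k-\zeta_k|\geq\delta\text{ for all }k\in\pm\Kt\}.$$
Spectral projections are integrals of the resolvent over the $\delta$-circles, and projections at distance less than $1$ have the same rank. Therefore {\em versality is open}: if $L$ is $\delta$-versal, and the resolvents of $L^N$ converge to that of $L$ in the norm $H^0\to X$, uniformly on $\Zt_v$, then $L^N$ is $\delta$-versal for large $N$.

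\subsection{The detuning symbol}
\label{SS::symbol}
We start with an approximate inverse for the convolution by $h$ on $\ZM[i]$.

\begin{lemma}
For any $\e_0>0$, there is a finitely supported sequence $\kappa$ such that $\sum\kappa_q=\sum q\kappa_q=0$ and
$$|(\kappa*h)(p)-\mathbf 1_{p=0}|\le\frac{\e_0}{1+|p|}.$$
\end{lemma}
\begin{proof}
Consider the distribution $\hat h=\sum h(p)e_p$. Then $(\partial_1+i\partial_2)\hat h=i\sum\bar p^2e_p$ is supported at the origin. So $\hat h$ is a holomorphic function of $x_1+ix_2$ on $\TM^2\setminus\{0\}$. It does not vanish identically there. Otherwise $h$ would be a polynomial of linear growth, hence additive, whereas $h(1+i)=-h(1)-h(i)\neq0$.

Let $\Delta_\ZM$ be the discrete Laplacian and $H=\Delta_\ZM^2h$. By homogeneity, $H(p)=O(|p|^{-3})$. The function
$$\hat H=(2\cos x_1+2\cos x_2-4)^2\,\hat h$$
is smooth away from the origin, and has finitely many zeros outside any disc around it. Choose a smooth function $\chi$ which vanishes near the origin and near these zeros. Since a cut-off at scale $r$ in the plane has $W^{1,1}$-norm $O(r)$, we can make $\|1-\chi\|_{W^{1,1}}$ as small as we wish.

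The Fourier coefficients $\kappa'$ of the smooth function $\chi/\hat H$ decay rapidly. The sequence $\kappa'*H-\mathbf 1_{p=0}$ has Fourier series $\chi-1$, so it is bounded by $\e_0/(2+2|p|)$. Truncating $\kappa'$ at $|q|\le R$ changes $(\kappa'*H)(p)$ by at most
$$\frac{C}{1+|p|}\sum_{|q|>R}(1+|q|)|\kappa'_q| .$$
We truncate far enough and put $\kappa=\Delta_\ZM^2\kappa'$.
\end{proof}

Take $\e_0=1/(32\,\#\Kt)$ and let $R_0$ be the radius of a disc centred at $0$ containing the support of $\kappa$. We assume from now on that $\Re k>R_0$ on $\Kt$.

Put $v_0=1+i\sqrt2$, so that $v_0\cdot q\neq0$ for $q\neq0$. To a real stress of zero mean we attach the {\em symbol}
\begin{equation}\label{E::symbol}
\sigma(k)=-|k|^2+\sum_{q\neq0}\frac i{v_0\cdot q}\,t(k+q,-q)\,t(k,q).
\end{equation}

\begin{proposition}
For each $\delta$, there are a family of real stresses of zero mean and a vector $v_1$, independent of $\zeta$, such that
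\begin{align*}
|\sigma(k)-i\,v_1\cdot k-\zeta_k|&\le\delta/2&&\text{for }k\in\pm\Kt,\\
\Re\sigma(k)&\le-\tfrac34|k|^2&&\text{for }k\notin\pm\Kt .
\end{align*}
\end{proposition}
\begin{proof}
The set $S=\Kt+\operatorname{supp}\kappa$ lies in the half-plane $\Re q>0$. Given $R>0$ and complex numbers $a_q$, $q\in S$, we define a real stress by
$$\beta_q=\begin{pmatrix}x_q&R\\0&0\end{pmatrix},\qquad\beta_{-q}=-\begin{pmatrix}0&0\\R&\bar x_q\end{pmatrix},\qquad x_q=-\frac{i(v_0\cdot q)a_q}R .$$
For $q\in S$, we find
\begin{align*}
t(k+q,-q)t(k,q)&=-\frac{\bar k}k\Big(R(k+q)+\bar x_q\overline{h(k+q)}\Big)(x_q\bar k+Rk),\\
t(k-q,q)t(k,-q)&=-\frac k{\bar k}\Big(x_qh(k-q)+R(\bar k-\bar q)\Big)(R\bar k+\bar x_qk).
\end{align*}
The difference of these two expressions enters \eqref{E::symbol} with the factor $i/(v_0\cdot q)$. Its term in $R^2$ is $-2R^2\,k\cdot q$. Collecting the powers of $R$, we get
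\begin{equation}\label{E::expansion}
\sigma(k)=-|k|^2+i\,v_1\cdot k+\Lambda(k)+\overline{\Lambda(-k)}+O(R^{-2}|k|^2),
\end{equation}
where $v_1=-2R^2\sum_{q\in S}q/(v_0\cdot q)$ and
$$\Lambda(k)=\sum_{q\in S}a_q\big(k\,h(k-q)-(k+q)h(k)\big).$$

For $\xi\in\CM^\Kt$, we choose $a_q=\sum_{j\in\Kt}\xi_j\,\bar j\,\kappa_{q-j}$. As the first moments of $\kappa$ vanish,
$$\Lambda(k)=\sum_{j\in\Kt}\xi_j\,\bar j\,k\,(\kappa*h)(k-j).$$
Put $\ell(k)=\Lambda(k)+\overline{\Lambda(-k)}$, $\xi_{-k}=\bar\xi_k$, and $\xi_k=0$ outside $\pm\Kt$. The lemma and the inequality $|j|\le|k|(1+|k\mp j|)$ give, for all $k\neq0$,
$$\big|\ell(k)-\xi_k|k|^2\big|\le\tfrac1{16}|k|^2\max_j|\xi_j| .$$
So the real linear map $\xi\mapsto(\ell(k)/|k|^2)_{k\in\Kt}$ is within $1/16$ of the identity. We can thus solve the equations $\ell(k)=|k|^2+\zeta_k$, $k\in\Kt$. The solution is affine in $\zeta$ and satisfies $\max|\xi_j|\le2$. Hence $|\ell(k)|\le|k|^2/8$ outside $\pm\Kt$. It remains to take $R$ large in \eqref{E::expansion}.
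\end{proof}

\subsection{Averaging along the drift}
\label{SS::averaging}
Let $T=T_{\beta(\zeta)}$ be the family just constructed.

\begin{proposition}
For $A$ large, the family
$$L_A=\Delta+A\,v_0\cdot\nabla+A^{1/2}\,T$$
is $\delta$-versal, with $v=Av_0+v_1$.
\end{proposition}
\begin{proof}
Condition 1) holds for large $A$. Let $N_A$ be the Fourier multiplier with eigenvalues $iA\,v_0\cdot k+\sigma(k)$. On $\Zt_v$, the distance from $\lambda$ to this eigenvalue is at least $\delta/2$ if $k\in\pm\Kt$, and at least $|k|^2/4$ otherwise. So $(\lambda-N_A)^{-1}$ is bounded from $H^0$ to $H^2$, uniformly in $A$. Its integrals over the $\delta$-circles give the projections $P_k$. It is therefore enough to prove that $\lambda-L_A$ is invertible and that
\begin{equation}\label{E::avg}
\|(\lambda-L_A)^{-1}-(\lambda-N_A)^{-1}\|_{H^0\to X}\longrightarrow0,
\end{equation}
uniformly on $\Zt_v$.

{\em An energy estimate.} We take adjoints for the scalar product $\langle-,-\rangle$ of $H^1$. As $\beta$ is real, the part $\Sigma_q$ of $\Sigma=T+T^*$ which shifts frequencies by $q$ has coefficients
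$$\rho(k+q)\beta_q\gamma(k)-\frac{|k|^2}{|k+q|^2}\,\rho(k)\beta_q\gamma(k+q).$$
These are bounded in $k$. The operator $B=\sum_q\Sigma_q/(i\,v_0\cdot q)$ is thus self-adjoint and bounded on every $H^s$, and $[v_0\cdot\nabla,B]=\Sigma$. For $E=1+A^{-1/2}B$, the terms of order $A^{1/2}$ cancel in
$$EL_A+L_A^*E=2\Delta+A^{-1/2}(B\Delta+\Delta B)+BT+T^*B .$$
Consequently
$$\Re\langle L_A\psi,E\psi\rangle\le-(1-CA^{-1/2})|\psi|_2^2+C|\psi|_2|\psi|_1 .$$
For large $A$ we have $0\le E\le2$. For $\Re\lambda\geq-1/2$, it follows that
\begin{equation}\label{E::energy}
|\psi|_2\le C\big(|(\lambda-L_A)\psi|_0+|\psi|_1\big),
\end{equation}
where $C$ does not depend on $A,\lambda,\zeta$.

{\em Passage to the limit.} Take sequences $A\to\infty$, $(\zeta,\lambda)\in\Zt_v$ and $\psi$, with $\psi$ bounded in $H^2$ and $f=(\lambda-L_A)\psi$ bounded in $H^0$. We claim that
\begin{equation}\label{E::claim}
\psi-(\lambda-N_A)^{-1}f\longrightarrow0\quad\text{in }X .
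\end{equation}
Both terms are bounded in $H^2$, so by compactness it suffices to check this on each Fourier coefficient. We may assume that $\lambda/A$ has a limit $\ell\in\CM\cup\{\infty\}$. The equation reads
\begin{equation}\label{E::mode}
(\lambda-iA\,v_0\cdot k+|k|^2)\psi_k=f_k+A^{1/2}\sum_qt(k+q,-q)\psi_{k+q}.
\end{equation}
If $\ell\neq i\,v_0\cdot k$, the $k$-th coefficients of both terms in \eqref{E::claim} tend to zero. There is at most one $k$ with $\ell=i\,v_0\cdot k$. For this $k$ and $q\neq0$, equation \eqref{E::mode} at $k+q$ gives
$$A^{1/2}\psi_{k+q}=\frac i{v_0\cdot q}\,t(k,q)\psi_k+o(1).$$
Inserting this in \eqref{E::mode}, we get
$$(\lambda-iA\,v_0\cdot k-\sigma(k))\psi_k=f_k+o(1).$$
The factor on the left is bounded away from zero, and the claim follows.

Suppose now that $|\psi|_2=1$ and $|f|_0\to0$. Then \eqref{E::claim} gives $|\psi|_1\to0$, in contradiction with \eqref{E::energy}. So $|\psi|_2\le C|(\lambda-L_A)\psi|_0$ on $\Zt_v$, for all large $A$. The operator $\lambda-L_A:H^2\to H^0$ is Fredholm of index zero, hence invertible. Now \eqref{E::avg} follows from \eqref{E::claim}.
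\end{proof}

\subsection{Homogenisation}
\label{SS::homogenisation}
From now on $A$ is fixed. The stress of $L_A$ does not come from a flow, and we will approximate it by rapidly oscillating ones. Put $\Gamma(q)=M(q)/|q|^2$.

\begin{lemma}
Let $d\in\{2,3\}$, let $S=-S$ be a finite set of non-zero Gaussian integers, and let $\beta^0$ and $\alpha_q$, $q\in S$, be families of stresses. If $d=3$, assume that
\begin{equation}\label{E::cancel}
\alpha_{-q}M(q)\alpha_q=\alpha_qM(q)\alpha_{-q}.
\end{equation}
Consider families of stresses
\begin{align*}
\beta^N&=\beta^0+N^{1-1/d}\sum_{q\in S}\alpha_qe_{Nq}+o(1),\\
\beta^\infty&=\beta^0+\sum_{q_1+\dots+q_d=0}\alpha_{q_d}\Gamma(q_1+\dots+q_{d-1})\cdots\alpha_{q_2}\Gamma(q_1)\alpha_{q_1},
\end{align*}
where the term $o(1)$ tends to zero for $\|-\|$, uniformly in $\zeta$. Let $\Zt$ be a closed subset of $\Bt\times\{\Re\lambda\geq-1/2\}$ on which $\lambda-\Delta-T_{\beta^\infty}$ is invertible. Then $\lambda-\Delta-T_{\beta^N}$ is invertible on $\Zt$ for large $N$, and its inverse converges to $(\lambda-\Delta-T_{\beta^\infty})^{-1}$ in the norm $H^0\to X$, uniformly on $\Zt$.
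\end{lemma}
\begin{proof}
Write $a=N^{1-1/d}$, $T_\infty=T_{\beta^\infty}$ and $G=(\lambda-\Delta)^{-1}$. The operator $G$ is uniformly bounded from $H^0$ to $H^2$, and its norm from $H^1$ to $H^2$ is $O((1+|\lambda|)^{-1/2})$. Thus $1-GT_\infty$ has a uniformly bounded inverse on $H^2$: by a Neumann series for large $|\lambda|$, and by compactness on the rest of $\Zt$.

{\em Elimination of the high modes.} Let $P$ be the projection on the modes $|k|\le N/4$, and $P'=1-P$. The multiplier $\Gamma_N=\gamma\,GP'\rho$ has symbol $M(p)/(\lambda+|p|^2)$ on $|p|>N/4$. Its norm is $O(1/N)$ on both $\ell^2$ and $\ell^{4/3}$, while multiplication by $\beta^N$ has norm $O(a)$. So $1-\Gamma_N\beta^N$ is invertible on these spaces. The equation $(\lambda-\Delta-T_{\beta^N})\psi=f$ is equivalent to the system
\begin{align}
\gamma P'\psi&=(1-\Gamma_N\beta^N)^{-1}\big(\Gamma_N\beta^N\gamma P\psi+\gamma\,GP'f\big),\label{E::high}\\
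(1-GT^N)P\psi&=GPf+GP\rho\,\beta^N(1-\Gamma_N\beta^N)^{-1}\gamma\,GP'f,\label{E::low}
\end{align}
where
$$T^N=\sum_{j\geq1}P\rho\,\beta^N(\Gamma_N\beta^N)^{j-1}\gamma P .$$
We will show that
\begin{equation}\label{E::eff}
\|G(T^N-T_\infty)\|_{H^2\to H^2}\longrightarrow0 .
\end{equation}

This implies the lemma. Indeed \eqref{E::low} is then uniquely solvable, and its last term is $O(a/N)|f|_0$ in $H^2$. So $P\psi$ differs from $(1-GT_\infty)^{-1}GPf$ by $o(1)|f|_0$ in $H^2$. By \eqref{E::tail} and \eqref{E::high}, both $GP'f$ and $P'\psi$ are $o(1)|f|_0$ in $X$. Finally,
$$(1-GT_\infty)^{-1}GP'f=GP'f+(1-GT_\infty)^{-1}GT_\infty GP'f$$
is also $o(1)|f|_0$ in $X$.

{\em Proof of \eqref{E::eff}.} The $j$-th term of $T^N$ has norm at most
$$C^ja^j/N^{j-1}=C^jN^{1-j/d}$$
from $H^1$ to $H^0$. So the terms with $j>d$ have a negligible sum. The first term is $PT_{\beta^0}P+o(1)$, because the oscillating part sends low modes to high ones.

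For $2\le j\le d$, we expand the factors $\beta^N$. A product containing a factor $\beta^0+o(1)$ is $O((a/N)^{j-1})$. The other products are indexed by $q_1,\dots,q_j\in S$. For large $N$, they vanish unless $q_1+\dots+q_j=0$, and then the intermediate sums belong to $S$. Starting from a low mode $k$, the intermediate frequencies are of the form $p=Nq+k+O(1)$ with $q\in S$. They are high, and
$$\frac{M(p)}{\lambda+|p|^2}=\frac1N\,\frac{M(q)}{\lambda N^{-2}+|q|^2}+O\Big(\frac{|k|}{N^2}\Big).$$
The remainders contribute an operator with finitely many frequency shifts and coefficients $O((a/N)^j|k|^2)$. It tends to zero as a map from $H^2$ to $H^0$.

We are left with the principal parts. If $j=2$ and $d=3$, those of $(q,-q)$ and $(-q,q)$ cancel by \eqref{E::cancel}, since $M$ is odd. If $j=d$, we have $a^d=N^{d-1}$. We obtain the sum defining $\beta^\infty-\beta^0$, with $M(q)/(\lambda N^{-2}+|q|^2)$ in place of $\Gamma(q)$. The difference is a stress of bounded degree and norm $O(\min(1,|\lambda|/N^2))$. After composition with $G$, its contribution to \eqref{E::eff} is
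$$O\big(\min(1,|\lambda|/N^2)\,(1+|\lambda|)^{-1/2}\big)=O(1/N).$$
It remains to note that $G(PT_\infty P-T_\infty)$ is $O(1/N)$ on $H^2$.
\end{proof}

\subsection{From stresses to flows}
We apply the lemma in two situations. In both, $g$ is an arbitrary family of real trigonometric polynomials.

{\em Pairs of waves.} Take $d=2$, $S=\{\pm q\}$, $b_\pm=1\pm g/4$ and
$$\alpha_q=\diag(b_+,-b_-),\qquad\alpha_{-q}=\diag(b_-,-b_+).$$
The oscillating stress is real and diagonal. The stress
$$\beta^\infty-\beta^0=\alpha_{-q}\Gamma(q)\alpha_q-\alpha_q\Gamma(q)\alpha_{-q}$$
is real, with entries
$$b=0,\qquad b'=(b_+^2-b_-^2)\,h(q)/|q|^2 .$$
This gives $b'=g$ for $q=1$, and $b'=ig$ for $q=i$.

{\em Triples of waves.} Take $q_1+q_2+q_3=0$ with $q_1\wedge q_2\neq0$, let $S=\{\pm q_1,\pm q_2,\pm q_3\}$, and consider the real flow
$$\Psi^N=N^{-1/3}\sum_{q\in S}w_qe_{Nq},\qquad w_{\pm q_1}=w_{\pm q_2}=1,\quad w_{\pm q_3}=\pm ig/2 .$$
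By \eqref{E::flow},
$$\beta(\Psi^N)=N^{2/3}\sum_{q\in S}w_qD(q)e_{Nq}+O(N^{-1/3}).$$
The stresses $\alpha_q=w_qD(q)$ satisfy \eqref{E::cancel}, so the lemma applies with $d=3$. The vanishing sums of three elements of $S$ are the permutations of $\pm(q_1,q_2,q_3)$. For a permutation $(p,q,r)$ of $(q_1,q_2,q_3)$, we use the identities
\begin{gather*}
\rho(p)D(p)=\tfrac i2(-p,\bar p),\qquad\rho(p+q)D(q)\gamma(p)=c(q,p),\\
D(r)\gamma(-r)=\tfrac i2\begin{pmatrix}\bar r^2\\-r^2\end{pmatrix}.
\end{gather*}
They show that the first row of $D(r)\Gamma(p+q)D(q)\Gamma(p)D(p)$ is
$$\frac{(q\wedge p)(|p|^2-|q|^2)}{4r^2}\,\Big(\frac1{\bar p},\ -\frac1p\Big).$$
The factor in front is symmetric in $p,q$. Summing over all permutations, we obtain the row
$$\frac{q_1\wedge q_2}4\sum_{\rm cyclic}(|p|^2-|q|^2)\Big(\frac{(\bar r/r)^2}{\overline{q_1q_2q_3}},\ -\frac1{q_1q_2q_3}\Big)=(t_0,\,0).$$
The opposite triple gives $(-t_0,0)$. Hence the real stress $\beta^\infty-\beta^0$ has entries $b=it_0g$ and $b'=0$. For the triple $(1,2i,-1-2i)$, we find
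$$t_0=\tfrac6{25}(1-2i)\neq0 .$$
Multiplying the triple by $i$ replaces $t_0$ by $-it_0$, and gives $b=t_0g$.

\begin{proof}[Proof of Theorem \ref{SS::versal}]
By \ref{SS::averaging}, there is a $\delta$-versal family of real stresses. We modify it four times. Each time, we take the current family as $\beta^\infty$ and replace it by $\beta^N$ with $N$ large. Versality is preserved, as it is open.

With a pair of waves in the direction $1$, we remove the real part of the entry $b'$. With a pair in the direction $i$, we remove its imaginary part. The family is now diagonal, and we write its entry $b$ as $it_0g+t_0g'$, with $g,g'$ real. The first triple replaces the part $it_0g$ by the stress of a flow $\Psi^N$. Keeping this $N$ fixed, we use the second triple to replace the part $t_0g'$ by the stress of a flow $\widetilde\Psi^{N'}$. The resulting family is $\beta(\Psi^N+\widetilde\Psi^{N'})$.
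\end{proof}

\section{Versal deformations and attracting tori}

\subsection{Two classical theorems}
\label{SS::classical}
The first is the persistence theorem for a normally attracting torus, proved by the graph transform.

\begin{theorem}[\cite{HPS,Ruelle}]
Let $E$ be a real Hilbert space and $r\geq2$. Let
$$\Phi_0(\theta,u)=(\theta+\Theta(u),U(u))$$
be analytic near $\TM^n\times\{0\}\subset\TM^n\times E$, with $U(0)=0$ and $\|DU(0)\|<1$. There are an arbitrarily small open ball $B\subset E$ around $0$ and $\delta_0>0$ with the following property. Any map $\Phi$ which is $\delta_0$-close in $C^{r+1}(\TM^n\times B)$ to the composition of $\Phi_0$ with a translation of $\TM^n$ maps onto itself the graph of a function $\TM^n\to B$ of $C^r$-norm at most $1$. This graph attracts $\TM^n\times B$ uniformly and exponentially, and depends continuously on $\Phi$ in the $C^0$-topology.
\end{theorem}

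The second is Moser's theorem with a modifying term. We say that $\omega\in\RM^n$ is {\em Diophantine} if $|m|^n|\omega\cdot m|$ is bounded below by a positive constant on $\ZM^n\setminus\{0\}$. Almost every vector is Diophantine.

\begin{theorem}[\cite{Moser,Zehnder}]
For all $n,l\geq1$ there is an integer $s$ with the following property. If $\omega$ is Diophantine, there is a continuous map $f\mapsto\eta(f)\in\RM^n$, defined near $0$ in $C^s(\TM^n,\RM^n)$ and vanishing at $0$, such that the vector field $\omega+\eta(f)+f(\theta)$ is conjugate to the constant field $\omega$ by a $C^l$-diffeomorphism.
\end{theorem}

\subsection{The slow dynamics}
\label{SS::slow}
Fix $n\geq2$ and $l\geq1$, and put $r=\max(s,l)+1$. In the proof of Proposition~\ref{SS::stable}, the cardinality of $\Kt$ does not depend on $R_0$. So we can choose a stable pair $(\Kt,\zeta^0)$ to which Theorem~\ref{SS::versal} applies. Let $\Tt\subset\CM^\Kt$ be its invariant torus. Choose $\tau>0$ such that the time $\tau$ map of the quotient field has a differential of norm less than $1$ at the stable zero. We denote by $\Phi_*$ the time $\tau$ map of $Y_{\zeta^0}$. These data depend only on $n$; we call them the {\em model}.

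Let $\Psi(\zeta)$ be a $\delta$-versal family of flows, where $\delta$ will be chosen in~\ref{SS::torus}. Put $\varphi_k=\Pi_ke_k$ and define linear forms by $\Pi_k=\varphi_k^*(-)\varphi_k$. By condition 3), $\varphi_k$ is $O(\delta)$-close to $e_k$ in $X$, and $\varphi_k^*$ is $O(\delta)$-close to the $k$-th Fourier coefficient as a form on $H^0$. As $Q:X\times X\to H^0$ is bounded, the numbers $C_{kpq}=2\varphi_k^*(Q(\varphi_p,\varphi_q))$ satisfy
\begin{equation}\label{E::coef}
C_{kpq}=c(p,q)+O(\delta)\qquad\text{for }k=p+q .
\end{equation}
Here and below, the constant in $O(\delta)$ depends only on the model. The other constants may depend on the family, but not on $\zeta$ or on the small number $\e>0$ which we now introduce.

We split the vector of eigenvalues as
$$(\lambda_k(\zeta))_{k\in\Kt}=i\omega(\zeta)+\xi(\zeta),\qquad\omega(\zeta)\in V,\quad\xi(\zeta)\perp iV,$$
put $\omega_{-k}=-\omega_k$, and restrict attention to the compact set
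$$\Bt_\e=\{\zeta\in\Bt:\ |\xi(\zeta)-\e\zeta^0|\le\e^2\}.$$
We write the solutions of \eqref{E::NS}, for the force $F_{\Psi(\zeta)}$, as
$$\psi=\Psi(\zeta)+\e\chi,\qquad\chi=\sum_{k\in\pm\Kt}z_k\varphi_k+y,$$
where $y\in H^3$ lies in the kernel of $\Pi=\sum\Pi_k$. These kernels are separable Hilbert spaces which vary continuously with $\zeta\in\Bt$. We identify their real parts, continuously in $\zeta$, with a fixed Hilbert space $E_0$. We allow complex solutions, for which $z_k$ and $z_{-k}$ are independent.

\begin{lemma}
For $\delta$ small, then $\e$ small and $\zeta\in\Bt_\e$, the time $\tau/\e$ map $\Phi$ of the equation is holomorphic on a complex neighbourhood of $\Tt\times\{0\}$ which depends only on the model. On this neighbourhood,
$$\Phi(z,y)=\big(e^{i\omega(\zeta)\tau/\e}\,\Phi_*(z),\,0\big)+O(\delta)+O(\e).$$
\end{lemma}
\begin{proof}
With $L=L_{\Psi(\zeta)}$, the equation becomes
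\begin{equation}\label{E::split}
\dot z_k=\lambda_kz_k+\e\varphi_k^*(Q(\chi,\chi)),\qquad\dot y=Ly+\e(1-\Pi)Q(\chi,\chi).
\end{equation}
The operators $L$ form a compact family of sectorial operators. By condition 2), the norm of $e^{tL}(1-\Pi)$ is at most $Ce^{-t/2}$ on $H^3$, and at most $Ct^{-1/2}e^{-t/2}$ from $H^2$ to $H^3$. As long as $|\chi|_3$ stays below a given bound, Duhamel's formula gives
$$|y(t)|_3\le Ce^{-t/2}|y(0)|_3+O(\e).$$
On $\Bt_\e$ we have $\lambda_k=i\omega_k+\e\zeta_k^0+O(\e^2)$. So the functions $\hat z_k=e^{-i\omega_kt}z_k$ satisfy
$$\frac{d\hat z_k}{dt}=\e\zeta^0_k\hat z_k+\frac\e2\sum_{p,q\in\pm\Kt}C_{kpq}\,e^{i(\omega_p+\omega_q-\omega_k)t}\hat z_p\hat z_q+O(\e^2+\e|y|_3).$$
The integral of the last term over $[0,\tau/\e]$ is $O(\e)$.

If $k=p+q$, the exponential equals $1$, because $\omega\in V$. If not, condition 1) and the bound $|\omega_k-v\cdot k|\le1/3$ give $|\omega_p+\omega_q-\omega_k|\geq1$. As $d\hat z/dt=O(\e)$, an integration by parts shows that the integral of such a term is $O(\e)$.

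By \eqref{E::coef} and Gronwall's lemma, $\hat z(t)$ is therefore within $O(\delta)+O(\e)$ of the solution of $Y_{\zeta^0}$ at time $\e t$. That solution is bounded up to time $\tau$ if it starts close enough to $\Tt$. If the bound on $|\chi|_3$ is chosen large enough, and then $\e$ small, it is thus never reached on $[0,\tau/\e]$.
\end{proof}

\subsection{The attracting torus}
\label{SS::torus}
Near $\Tt$, choose analytic coordinates $(\theta,u')$ such that $\TM^n$ acts by translation on $\theta$ and $\Tt=\{u'=0\}$. Put $u=(u',y)$. The map $\Phi_0(z,y)=(\Phi_*(z),0)$ satisfies the assumptions of the first theorem of~\ref{SS::classical}. The corresponding $B$ and $\delta_0$ depend only on the model and on $r$.

By the lemma and Cauchy's inequalities, $\Phi$ is within $O(\delta)+O(\e)$ of a translate of $\Phi_0$ in $C^{r+1}$. We now fix $\delta$ so that the first term is less than $\delta_0/2$. This fixes the family $\Psi(\zeta)$.

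\begin{proposition}
For $\e$ small and $\zeta\in\Bt_\e$, the semiflow \eqref{E::NS} has an exponentially attracting invariant torus of class $C^r$, parametrised by $\theta$. The motion on it is given by
$$\dot\theta=\omega(\zeta)+f_\zeta(\theta),\qquad\|f_\zeta\|_{C^r}=O(\e),$$
and $f_\zeta$ depends continuously on $\zeta$ in $C^{r-1}$.
\end{proposition}
\begin{proof}
For small $\e$, the map $\Phi$ has an invariant graph which attracts $\TM^n\times B$. The image of this graph under the semiflow, for a short time, lies in $\TM^n\times B$. It is mapped onto itself by $\Phi$, since $\Phi$ commutes with the semiflow. By uniform attraction, it is contained in the graph. So the graph is invariant under the semiflow. It attracts exponentially in continuous time too, because the semiflow is uniformly Lipschitz near it for times in $[0,\tau/\e]$.

By \eqref{E::split}, $\dot z$ is the sum of the rotation field $(i\omega_kz_k)$ and of $\e$ times a polynomial in $(z,y)$ with bounded coefficients. The rotation field contributes the constant $\omega(\zeta)$ to $\dot\theta$. The estimate on $f_\zeta$ thus follows from the $C^r$-bound on the graph. The graph depends continuously on $\zeta$ in $C^0$, hence in $C^{r-1}$ by interpolation.
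\end{proof}

\subsection{Quasi-periodic attractors over a Cantor set}
\label{SS::main}
It remains to solve for the detuning parameters.

\begin{theorem}
Let $n\geq2$ and $l\geq1$. There are a continuous family of real trigonometric polynomials $\Psi(\zeta)$ and an open ball $\Omega\subset\RM^n$ with the following property. For every Diophantine vector $\omega^*\in\Omega$ and every sufficiently small $\e>0$, there is a parameter $\zeta$ such that the Navier--Stokes equation \eqref{E::NS}, with the time-independent force $F_{\Psi(\zeta)}$, has an invariant $n$-torus of class $C^l$, and:
\begin{enumerate}
\item[{\rm 1)}] the torus attracts exponentially a neighbourhood of itself in $H^3$;
\item[{\rm 2)}] the flow on it is $C^l$-conjugate to the linear flow of frequency $\omega^*$;
\item[{\rm 3)}] it lies within distance $O(\e)$ of the steady solution $\Psi(\zeta)$.
\end{enumerate}
\end{theorem}
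\begin{proof}
The vector $\varpi=(v\cdot k)_{k\in\Kt}$ belongs to $V$. Let $\Omega\subset V\simeq\RM^n$ be a ball around $\varpi$ on which $\max_k|\omega_k-\varpi_k|\le1/8$, and let $\omega^*\in\Omega$ be Diophantine.

For small $\e$, Moser's theorem applies to the fields $\omega^*+f_\zeta$, $\zeta\in\Bt_\e$. It gives a continuous map $\zeta\mapsto\eta(f_\zeta)\in V$, which tends to zero uniformly as $\e\to0$. By Tietze's theorem, it extends to a continuous map $\eta_\e:\Bt\to V$ with the same property. Write $\lambda(\zeta)=(\lambda_k(\zeta))_{k\in\Kt}$ and consider the continuous map
$$\zeta\longmapsto\zeta-\lambda(\zeta)+i\omega^*+i\eta_\e(\zeta)+\e\zeta^0 .$$
By condition 2) of versality, the components of its values are bounded by $\delta+1/8+o(1)$. For small $\e$, it therefore sends $\Bt$ into itself, and has a fixed point $\zeta$ by Brouwer's theorem. At this point,
$$\xi(\zeta)=\e\zeta^0,\qquad\omega(\zeta)=\omega^*+\eta_\e(\zeta).$$
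The first equality shows that $\zeta\in\Bt_\e$, so Proposition~\ref{SS::torus} provides an attracting torus. By the second, the field on this torus is $\omega^*+\eta(f_\zeta)+f_\zeta$, which is conjugate to $\omega^*$. Property 3) follows from the scaling $\psi=\Psi(\zeta)+\e\chi$.
\end{proof}

Every orbit on such a torus is dense in it, so the torus is a minimal attractor. By parabolic smoothing, it also attracts a neighbourhood for the energy norm. Rescaling velocity and time, a force of $L^2$-norm at most $\nu^{-2}$ at viscosity $1$ becomes a force of norm at most $1$ at viscosity $\nu$. We thus obtain the weak conjecture of Kolmogorov in the following form.

\begin{corollary}
Let $d(\nu)$ be the supremum of the Hausdorff dimensions of the minimal attractors of the Navier--Stokes equations on $\TM^2$ with viscosity $\nu$, taken over all smooth time-independent forces of zero mean and $L^2$-norm at most $1$. Then $d(\nu)$ tends to infinity as $\nu$ tends to $0$.
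\end{corollary}

\begin{thebibliography}{99}

\bibitem{AS} A.~Agrachev and A.~Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, {\em J. Math. Fluid Mech.} 7 (2005).

\bibitem{ArioliKoch} G.~Arioli and H.~Koch, A Hopf bifurcation in the planar Navier--Stokes equations, {\em J. Math. Fluid Mech.} 23 (2021).

\bibitem{Arnold} V.I.~Arnold, Kolmogorov's hydrodynamic attractors, {\em Proc. Roy. Soc. London A} 434 (1991).

\bibitem{AK} V.I.~Arnold and B.A.~Khesin, {\em Topological methods in hydrodynamics}, Springer, 1998.

\bibitem{BV} A.V.~Babin and M.I.~Vishik, {\em Attractors of evolution equations}, North-Holland, 1992.

\bibitem{CP} Z.-M.~Chen and W.G.~Price, Remarks on the time dependent periodic Navier--Stokes flows on a two-dimensional torus, {\em Comm. Math. Phys.} 207 (1999).

\bibitem{CI} A.~Chenciner and G.~Iooss, Bifurcations de tores invariants, {\em Arch. Rational Mech. Anal.} 69 (1979).

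\bibitem{CFT} P.~Constantin, C.~Foias and R.~Temam, On the dimension of the attractors in two-dimensional turbulence, {\em Physica D} 30 (1988).

\bibitem{FSS} U.~Frisch, Z.S.~She and P.L.~Sulem, Large-scale flow driven by the anisotropic kinetic alpha effect, {\em Physica D} 28 (1987).

\bibitem{GvS} M.~Garay and D.~van Straten, Versal deformations of vector field singularities, arXiv preprint, November 2020.

\bibitem{Henry} D.~Henry, {\em Geometric theory of semilinear parabolic equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{HPS} M.W.~Hirsch, C.C.~Pugh and M.~Shub, {\em Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{Hopf} E.~Hopf, A mathematical example displaying features of turbulence, {\em Comm. Pure Appl. Math.} 1 (1948).

\bibitem{Landau} L.D.~Landau, On the problem of turbulence, {\em Dokl. Akad. Nauk SSSR} 44 (1944).

\bibitem{Liu} V.X.~Liu, A sharp lower bound for the Hausdorff dimension of the global attractors of the 2D Navier--Stokes equations, {\em Comm. Math. Phys.} 158 (1993).

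\bibitem{Marchioro} C.~Marchioro, An example of absence of turbulence for any Reynolds number, {\em Comm. Math. Phys.} 105 (1986).

\bibitem{Montalto} R.~Montalto, The Navier--Stokes equation with time quasi-periodic external force: existence and stability of quasi-periodic solutions, {\em J. Dynam. Differential Equations} 33 (2021).

\bibitem{Moser} J.~Moser, A rapidly convergent iteration method and non-linear differential equations II, {\em Ann. Scuola Norm. Sup. Pisa} 20 (1966).

\bibitem{Polacik} P.~Pol\'a\v cik, Complicated dynamics in scalar semilinear parabolic equations in higher space dimension, {\em J. Differential Equations} 89 (1991).

\bibitem{Ruelle} D.~Ruelle, {\em Elements of differentiable dynamics and bifurcation theory}, Academic Press, 1989.

\bibitem{RT} D.~Ruelle and F.~Takens, On the nature of turbulence, {\em Comm. Math. Phys.} 20 (1971).

\bibitem{Sell} G.R.~Sell, Bifurcation of higher dimensional tori, {\em Arch. Rational Mech. Anal.} 69 (1979).

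\bibitem{Vakulenko} S.~Vakulenko, Strange attractors for Oberbeck--Boussinesq model, {\em J. Dynam. Differential Equations} 33 (2021).

\bibitem{VR} S.Ya.~Vyshkind and M.I.~Rabinovich, The phase stochastization mechanism and the structure of wave turbulence in dissipative media, {\em Soviet Phys. JETP} 44 (1976).

\bibitem{WFO} J.-M.~Wersinger, J.M.~Finn and E.~Ott, Bifurcation and ``strange'' behavior in instability saturation by nonlinear three-wave mode coupling, {\em Phys. Fluids} 23 (1980).

\bibitem{Zehnder} E.~Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, {\em Comm. Pure Appl. Math.} 28 (1975).

\end{thebibliography}
\end{document}
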